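\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\crn}{\operatorname{cr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\title{The Density of Gap-planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is \emph{$k$-gap-planar} if it can be drawn so that every crossing is charged to one of its two edges and no edge is charged more than $k$ times. We prove that a $k$-gap-planar graph with $n$ vertices has at most $\frac34(3+\sqrt{24k+1})\,n$ edges. This improves the best known bound for every $k\ge3$, and lowers the coefficient of $\sqrt k\cdot n$ from $5.23$ to $3.68$. We also show that the coefficient cannot be lowered to $3.26$. The upper bound comes from a new inequality for the crossing number of an arbitrary graph, which contains Euler's bound and the Harary--Hill bound as special cases. It raises the asymptotic constant in the Crossing Lemma from $1/27.3$ to $1/13.5$.
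\end{abstract}

\section{Introduction}

Research on \emph{beyond-planar} graphs asks how much of the theory of planar graphs survives when crossings are allowed but restricted. Usually the first question about such a family is its \emph{density}, the largest number of edges that an $n$-vertex member can have. For \emph{$k$-planar graphs}, which can be drawn with at most $k$ crossings on each edge, this question has been studied intensively (see, e.g.,~\cite{Ack,BFKP,PRTT,PT}).

Bae et al.~\cite{Bae} introduced \emph{$k$-gap-planar graphs} as a model for cased drawings, where one of the two edges at each crossing is interrupted. An edge may have any number of crossings, but it may be interrupted at most $k$ times. They proved that a $k$-gap-planar graph on $n\ge 3$ vertices has at most $\max(5.58\sqrt k,\,17.17)\cdot n$ edges, and they found the tight bound $5n-10$ for $k=1$. Later work has treated bipartite $1$-gap-planar graphs~\cite{BP} and shallow minors of $k$-gap-planar graphs~\cite{Wood}.

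The bound for general $k$ comes from the Crossing Lemma~\cite{ACNS,Lei}, which says that a graph with $n$ vertices and $m\ge 4n$ edges has crossing number $\crn(G)\ge c\,m^3/n^2$. For sufficiently large $m/n$, the constant $c$ has been raised from $1/31.1$~\cite{PRTT}, the value used in~\cite{Bae}, to $1/29$~\cite{Ack} and $1/27.48$~\cite{BK}. The best value we know of is $648/17689\approx1/27.3$, valid for $m\ge7.39n$ and due to B\"ungener, Franz, Kaufmann, and Pfister~\cite{BFKP}. It gives at most $5.23\sqrt k\cdot n$ edges for $k\ge2$. In the other direction, $2k$-planar graphs are $k$-gap-planar~\cite{Bae}, so the $2k$-planar grid graphs of Pach and T\'oth~\cite{PT} give about $2.72\sqrt k\cdot n$ edges for large $k$.

In this paper we improve both bounds, so that their ratio for large $k$ drops from about $1.92$ to less than $1.13$. We prove the following.
\begin{itemize}
\item A $k$-gap-planar graph with $n$ vertices has at most
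\[
\tfrac34\bigl(3+\sqrt{24k+1}\bigr)\,n\;<\;\bigl(3.675\sqrt k+3\bigr)\,n
\]
edges, for all $k\ge1$ (Section~\ref{sec:density}). This is better than the earlier bounds for every $k\ge3$. For $k\le2$ and large $n$, the earlier bounds remain better.

\item For every integer $d\ge3$, every graph $G$ with $n\ge d$ vertices and $m$ edges satisfies
\[
\crn(G)\ge\binom{d-1}{2}\left(m-dn+\binom{d+1}{2}\right)
\]
(Section~\ref{ssec:proof}). As a consequence, the Crossing Lemma holds with $c=\frac2{27}-o(1)$ as $m/n\to\infty$.

\item For large $k$ and $n$, some $k$-gap-planar graphs have more than $3.26\sqrt k\cdot n$ edges (Section~\ref{ssec:lower}).

\item In the density bound for $k$-planar graphs, the coefficient of $\sqrt k\cdot n$ drops from $3.70$ to $2.60$ (Section~\ref{sec:other}).
\end{itemize}

The recent improvements of the Crossing Lemma analyze drawings with few crossings per edge and then sample vertices at random. We instead extend the polynomial method by which OpenAI~\cite{OAI} determined the crossing number of the complete graph, as presented by Balko~\cite{Balko} and by Schaefer and \v{S}tefankovi\v{c}~\cite{SS}. From that proof we take the use of symmetric polynomials in numerical vertex labels together with Tutte's signed crossing counts~\cite{Tutte}. We also take its three main steps: a bilinear form that saves a factor of two, a nondegeneracy statement at a single vertex, and a descent by polynomial division.

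That proof uses Lagrange interpolation on the whole vertex set, both to produce cycles and to isolate one vertex. Neither use is available when edges are missing. We replace the cycles by \emph{flows of higher order}, and prove versions of the last two steps for them (Lemmas~\ref{lem:division} and~\ref{lem:local}). We avoid isolating a vertex by means of a dimension count in which the unknown terms cancel (Lemma~\ref{lem:recursion}).

Section~\ref{sec:prelim} fixes notation and collects basic facts, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries and basic results}\label{sec:prelim}

All graphs are finite and simple. For a graph $G=(V,E)$ we put $n=|V|$ and $m=|E|$, and $N(v)$ is the set of neighbors of $v$. In a \emph{drawing}, edges are simple curves that avoid all vertices other than their ends. Two edges have finitely many common interior points, each of them a proper crossing, and no three edges cross at one point. The \emph{crossing number} $\crn(G)$ is the least number of crossings in a drawing of $G$. It is well known that this minimum is attained by a polygonal drawing that is \emph{simple}: adjacent edges do not cross, and any two edges cross at most once.

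A drawing $\Gamma$ is \emph{$k$-gap-planar} if its crossings can be charged to edges passing through them, with at most $k$ crossings charged to each edge. A graph is $k$-gap-planar if it has such a drawing. Counting charges shows that
\begin{equation}\label{eq:gap}
\crn(G)\le km\qquad\text{for every $k$-gap-planar graph $G$.}
\end{equation}
For the lower bound we need the following characterization, where $\Gamma[E']$ is the part of $\Gamma$ formed by the edges in $E'$.

\begin{theorem}[Bae et al.~\cite{Bae}]\label{thm:hall}
A drawing $\Gamma$ is $k$-gap-planar if and only if $\Gamma[E']$ has at most $k|E'|$ crossings for all $E'\subseteq E$.
\end{theorem}

\paragraph{Polynomials and flows.}
Let $\cP_a$ be the space of real polynomials of degree at most $a$ in one variable $t$. Let $\cS_a$ be the space of real symmetric polynomials in $x,y$ of degree at most $a$ in each variable, with $\cS_{-1}=\cS_{-2}=\{0\}$. For all $a\ge-2$,
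\[
s_a:=\dim\cS_a=\tfrac12(a+1)(a+2).
\]

We identify the vertices of $G$ with distinct real numbers, chosen arbitrarily. An \emph{arc} is an ordered pair $e=(v,w)$ of adjacent vertices, its reverse is $\bar e=(w,v)$, and $\vec E$ is the set of all arcs. We fix an orientation of each edge, and thus regard $E$ as a subset of $\vec E$. For $S\in\cS_a$ we write $S(e)=S(v,w)$, so that $S(\bar e)=S(e)$.

For an integer $b\ge0$, a \emph{flow of order $b$} is a function $z\colon\vec E\to\R$ such that $z(\bar e)=-z(e)$ for all arcs $e$, and
\[
\sum_{w\in N(v)}p(w)\,z(v,w)=0\qquad\text{for all $v\in V$ and $p\in\cP_b$.}
\]
These flows form a vector space $Z_b$. We have $Z_0\supseteq Z_1\supseteq\cdots$, and $Z_0$ is the cycle space of $G$. In rigidity theory, the elements of $Z_b$ appear as the stresses of Kalai's hyperconnectivity matrix~\cite{Kalai} for points on the moment curve; see also~\cite{CS}. Part~(b) of the next lemma is the usual count for that matrix.

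\begin{lemma}\label{lem:flows}
Let $b\ge0$.
\begin{enumerate}
\item[(a)] If $z\in Z_b$ and $S\in\cS_b$, then $e\mapsto S(e)z(e)$ belongs to $Z_0$.
\item[(b)] If $n\ge b+1$, then $\dim Z_b\ge m-(b+1)n+s_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $p(t)=S(v,t)$ in the condition at $v$.

For (b), consider the linear map $\cP_b^V\to\R^E$ that sends $(p_v)_{v\in V}$ to $(p_v(w)-p_w(v))_{(v,w)\in E}$. The space $Z_b$ is the orthogonal complement of its image. Its kernel contains $(S(v,t))_{v\in V}$ for every $S\in\cS_b$. Since $n\ge b+1$, this family determines $S$. So the map has rank at most $(b+1)n-s_b$.
\end{proof}

\paragraph{Signed crossings.}
Fix a simple polygonal drawing $\Gamma$ of $G$. For arcs $e$ and $f$, let $I(e,f)=1$ if $e$ crosses $f$ from the right of $f$ to its left. Let $I(e,f)=-1$ if it crosses in the other direction, and $I(e,f)=0$ if they do not cross. For each vertex $v$, list the arcs leaving $v$ in counterclockwise order as $e^v_1,\dots,e^v_{\deg v}$.

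The next lemma expresses the fact that two closed curves in the plane have intersection number zero. It is known in equivalent forms~\cite{Balko,OAI,SS,Tutte}, and we include a short proof.

\begin{lemma}\label{lem:tutte}
Let $T\colon\vec E\times\vec E\to\R$ belong to $Z_0$ as a function of either argument when the other is fixed. Then
\[
\sum_{e,f\in E}I(e,f)\,T(e,f)+\sum_{v\in V}\Bigl(\sum_{j<i}T(e^v_i,e^v_j)+\frac12\sum_iT(e^v_i,e^v_i)\Bigr)=0 .
\]
\end{lemma}
\begin{proof}
The hypothesis says that $T\in Z_0\otimes Z_0$. By linearity we may assume that $T(e,f)=z'(e)z(f)$ with $z,z'\in Z_0$. Write $z$ as a linear combination of directed cycles, and let $\omega$ be the same combination of their winding numbers. Then $\omega$ is constant on each region of the complement of $\Gamma$. Along any arc $f$, its value on the left exceeds its value on the right by $z(f)$.

Let $h(e)$ be the average of the values of $\omega$ on the two sides of the arc $e$, next to its tail. As we walk along $e$, both values change by $I(e,f)z(f)$ at the crossing with $f$. Hence $h(\bar e)-h(e)=\sum_{f\in E}I(e,f)z(f)$. Multiplying by $z'(e)$ and summing over $e\in E$ gives
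\[
\sum_{e,f\in E}I(e,f)z'(e)z(f)=-\sum_{e\in\vec E}z'(e)h(e).
\]
At a vertex $v$ we have $h(e^v_i)=\omega_v+\sum_{j<i}z(e^v_j)+\frac12z(e^v_i)$, where $\omega_v$ is the value of $\omega$ just to the right of $e^v_1$. The terms with $\omega_v$ cancel because $\sum_iz'(e^v_i)=0$, and the identity follows.
\end{proof}

\section{Density of $k$-gap-planar graphs}\label{sec:density}

Our upper bound rests on the following inequality. For $d=3$ it is the bound $\crn(G)\ge m-3n+6$ given by Euler's formula.

\begin{theorem}\label{thm:cross}
Let $d\ge3$ be an integer. Every graph $G$ with $n\ge d$ vertices and $m$ edges satisfies
\[
\crn(G)\ge\binom{d-1}{2}\left(m-dn+\binom{d+1}{2}\right).
\]
\end{theorem}

We postpone the proof to Section~\ref{ssec:proof} and first derive the density bound. Choosing $d$ close to $2m/(3n)$ gives a Crossing Lemma.

\begin{corollary}\label{cor:lemma}
Every graph $G$ with $n$ vertices and $m\ge3n$ edges satisfies
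\[
\crn(G)\ge\frac{m(m-3n)(2m-3n)}{27n^2}.
\]
\end{corollary}
\begin{proof}
Let $\rho=m/n$, and choose an integer $d\ge3$ with $\frac32(d-1)\le\rho\le\frac32d$. Since $\rho<n/2$, we have $d\le n$. Put
\[
\ell(t)=\binom{d-1}{2}(t-d)\qquad\text{and}\qquad g(t)=\frac{t(t-3)(2t-3)}{27}.
\]
For $j\in\{d-1,d\}$, both functions take the value $j(j-1)(j-2)/4$ at $t=\frac32j$. As $g$ is convex for $t\ge\frac32$, it follows that $\ell(\rho)\ge g(\rho)$. Theorem~\ref{thm:cross} now gives $\crn(G)\ge\ell(\rho)n\ge g(\rho)n$.
\end{proof}

\begin{theorem}\label{thm:density}
For every $k\ge0$, a $k$-gap-planar graph with $n$ vertices has at most $\frac34\bigl(3+\sqrt{24k+1}\bigr)\,n$ edges.
\end{theorem}
\begin{proof}
The claimed bound is at least $3n$, so we may assume that $\rho=m/n>3$. By~\eqref{eq:gap} and Corollary~\ref{cor:lemma}, we have $(\rho-3)(2\rho-3)\le27k$. The larger root of the corresponding equation is $\frac34(3+\sqrt{24k+1})$.
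\end{proof}

Table~\ref{tab} compares this with the earlier bounds. The ratio $\frac34(3+\sqrt{24k+1})/\sqrt k$ decreases with $k$, is below $5$ for $k=3$, and tends to $\sqrt{13.5}<3.675$. So Theorem~\ref{thm:density} is an improvement for every $k\ge3$. For a specific $k$, applying Theorem~\ref{thm:cross} directly may give slightly more. For instance, $d=6$ shows that a $3$-gap-planar graph on $n\ge6$ vertices has at most $\frac{60}{7}n-30$ edges.

\begin{table}[ht]
\centering
\begin{tabular}{l|cccccc}
$k$ & 2 & 3 & 4 & 5 & 10 & 100\\ \hline
Bae et al.~\cite{Bae} & 17.17 & 17.17 & 17.17 & 17.17 & 17.65 & 55.80\\
From~\eqref{eq:gap} and~\cite{BFKP} & 7.39 & 9.05 & 10.45 & 11.69 & 16.53 & 52.25\\
Theorem~\ref{thm:density} & 7.50 & 8.66 & 9.64 & 10.50 & 13.90 & 39.00
\end{tabular}
\caption{Upper bounds on $m/n$ for $k$-gap-planar graphs, rounded up.}\label{tab}
\end{table}

\subsection{Proof of Theorem~\ref{thm:cross}}\label{ssec:proof}

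Fix $d\ge3$. We use induction on $n$. If $n=d$, then $m\le\binom d2=d^2-\binom{d+1}2$, so the bound is at most zero. Suppose that $n>d$. Deleting a vertex of degree at most $d$ does not decrease $m-dn$ and does not increase the crossing number. We may therefore assume that every vertex has degree greater than $d$.

Let $\Gamma$ be a simple polygonal drawing of $G$ with $\crn(G)$ crossings. Let $\cX\subseteq E\times E$ be the set of ordered pairs of crossing edges, so that $|\cX|=2\crn(G)$.

We work with flows whose values are polynomials. For $a\ge-2$ and $b\ge0$, let $\cF_{a,b}$ be the space of families $F=(F_f)_{f\in\vec E}$ with $F_f\in\cS_a$ and $F_{\bar f}=-F_f$ such that
\[
\sum_{w\in N(v)}p(w)\,F_{vw}=0\qquad\text{for all $v\in V$ and $p\in\cP_b$.}
\]
Here $F_{vw}$ is short for $F_{(v,w)}$. Expanding in a basis of $\cS_a$ shows that
\begin{equation}\label{eq:dimF}
\dim\cF_{a,b}=s_a\dim Z_b .
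\end{equation}
For every fixed arc $e$, the function $f\mapsto F_f(e)$ belongs to $Z_b$.

Define the \emph{evaluation map}
\[
\ev_a\colon\cF_{a,a+2}\to\R^{\cX},\qquad(\ev_aF)(e,f)=F_f(e).
\]
Let $r_a$ be its rank and $K_a$ its kernel. Note that $r_a=0$ and $K_a=\{0\}$ for $a\in\{-1,-2\}$. We show that $r_a\le\crn(G)$, and then bound $r_a$ from below in terms of $r_{a-2}$.

For an arc $f=(v,w)$, let
\[
Q_f(x,y)=(x-v)(x-w)(y-v)(y-w)\in\cS_2 .
\]
Then $Q_f(e)=Q_e(f)$, and this number is zero exactly when $e$ and $f$ have a common endpoint. As $\Gamma$ is simple, it is nonzero for all $(e,f)\in\cX$.

\begin{lemma}\label{lem:isotropic}
For every $a\ge0$ we have $r_a\le\crn(G)$.
\end{lemma}
\begin{proof}
Consider the bilinear form
\[
\langle\xi,\eta\rangle=\sum_{(e,f)\in\cX}I(e,f)\,Q_f(e)\,\xi(e,f)\,\eta(f,e)
\]
on $\R^{\cX}$. Its matrix has exactly one nonzero entry in each row and each column, so the form is nondegenerate.

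Let $F,H\in\cF_{a,a+2}$, and put $T(e,f)=Q_f(e)F_f(e)H_e(f)$. For fixed $e$, this is the product of the flow $f\mapsto F_f(e)$ of order $a+2$ and the polynomial $Q_eH_e\in\cS_{a+2}$. By Lemma~\ref{lem:flows}(a), it belongs to $Z_0$. By symmetry, the same holds for fixed $f$. So Lemma~\ref{lem:tutte} applies. Its vertex terms vanish because of the factor $Q_f(e)$, and we get $\langle\ev_aF,\ev_aH\rangle=0$.

The image of $\ev_a$ is thus contained in its own orthogonal complement, which has dimension $|\cX|-r_a$. Hence $r_a\le|\cX|/2$.
\end{proof}

The \emph{trace} of $F\in\cF_{c,b}$ is the family $\tau F$ of univariate polynomials
\[
(\tau F)_{vw}(t)=F_{vw}(v,t),\qquad(v,w)\in\vec E .
\]
If the trace vanishes, then we can divide by $Q$, and the division raises the order of the flow.

\begin{lemma}\label{lem:division}
Let $b\ge0$ and $0\le c\le b+2$. If $F\in\cF_{c,b}$ and $\tau F=0$, then there is an $F'\in\cF_{c-2,b+2}$ with $F_f=Q_fF'_f$ for all arcs $f$.
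\end{lemma}
\begin{proof}
Let $f=(v,w)$. We have $F_f(v,t)=0$ and $F_f(w,t)=-F_{wv}(w,t)=0$. Since $F_f$ is symmetric, all four factors of $Q_f$ divide it. The quotients satisfy $F'_f\in\cS_{c-2}$ and $F'_{\bar f}=-F'_f$.

Fix a vertex $v$, and put $M_i=\sum_{w\in N(v)}w^iF'_{vw}\in\cS_{c-2}$. We must show that $M_i=0$ for $0\le i\le b+2$. Dividing the equation $\sum_ww^iF_{vw}=0$ by $(x-v)(y-v)$ gives
\[
M_{i+2}-(x+y)M_{i+1}+xyM_i=0\qquad(0\le i\le b).
\]
With $U_i=M_{i+1}-yM_i$, this reads $U_{i+1}=xU_i$. So $U_{b+1}=x^{b+1}U_0$. But $U_{b+1}$ has degree at most $c-2\le b$ in $x$, and therefore $U_0=\dots=U_{b+1}=0$. It follows that $M_i=y^iM_0$ for $0\le i\le b+2$. As $M_{b+2}$ has degree at most $b$ in $y$, all these polynomials vanish.
\end{proof}

The next lemma is purely algebraic. We shall apply it to the neighbors of a vertex, listed in their order around that vertex.

\begin{lemma}\label{lem:local}
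Let $a\ge0$ and $D\ge a+3$, and let $w_1,\dots,w_D$ be distinct real numbers in any order. Let $\Psi$ be the space of tuples $\psi=(\psi_1,\dots,\psi_D)\in\cP_{a+2}^D$ such that $\sum_ip(w_i)\psi_i=0$ for all $p\in\cP_a$.
\begin{enumerate}
\item[(a)] We have $\dim\Psi=(a+3)(D-a-1)$, and the map $\psi\mapsto(\psi_i(w_i))_{i}$ from $\Psi$ to $\R^D$ is onto.
\item[(b)] Let $\phi_1,\dots,\phi_D\in\cP_a$ satisfy $\sum_jp(w_j)\phi_j=0$ for all $p\in\cP_{a+2}$. Suppose that
\begin{equation}\label{eq:pair}
\sum_{j<i}\phi_j(w_i)\,\psi_i(w_j)=0
\end{equation}
for every $\psi\in\Psi$ with $\psi_1(w_1)=\dots=\psi_D(w_D)=0$. Then $\phi_1=\dots=\phi_D=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For each of the $a+3$ powers of $t$, the coefficients of that power in $\psi_1,\dots,\psi_D$ must lie in the kernel of a Vandermonde matrix of rank $a+1$. This gives the dimension.

Given an index $h$, choose a set $J$ of $a+2$ indices that contains $h$. Let $c_i=\prod_{j\in J\setminus\{i\}}(w_i-w_j)^{-1}$ for $i\in J$, and $c_i=0$ otherwise. By Lagrange interpolation, $\sum_ic_ip(w_i)=0$ for all $p\in\cP_a$. So $\psi_i(t)=c_i\prod_{j\in J\setminus\{h\}}(t-w_j)$ defines an element of $\Psi$. It is mapped to the $h$-th unit vector.

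\medskip
(b) The left-hand side of~\eqref{eq:pair} is a linear functional of $\psi\in\cP_{a+2}^D$. It vanishes on all solutions of the equations $\sum_iw_i^r\psi_i=0$ $(0\le r\le a)$ and $\psi_i(w_i)=0$ $(1\le i\le D)$, so it is a linear combination of these equations. That is, there are linear functionals $\nu_0,\dots,\nu_a$ on $\cP_{a+2}$ and real numbers $\lambda_1,\dots,\lambda_D$ such that
\begin{equation}\label{eq:mult}
\sum_{r=0}^a\nu_r(p)\,w_i^r+\sum_{j:\,j<i}p(w_j)\,\phi_j(w_i)=\lambda_i\,p(w_i)
\end{equation}
for all $i$ and all $p\in\cP_{a+2}$. For $0\le i\le D$, define a linear map $W_i\colon\cP_{a+2}\to\cP_a$ by
\[
W_ip=\sum_{r=0}^a\nu_r(p)\,t^r+\sum_{j=1}^{i}p(w_j)\,\phi_j .
\]
The assumption on $\phi_1,\dots,\phi_D$ gives $W_D=W_0$, so from now on we read indices modulo $D$. By the definition and by~\eqref{eq:mult}, we have $W_ip-W_{i-1}p=p(w_i)\phi_i$ and $(W_{i-1}p)(w_i)=\lambda_ip(w_i)$. In particular,
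\begin{equation}\label{eq:zeros}
p(w_i)=0\quad\Longrightarrow\quad W_{i-1}p=W_ip\ \text{ and }\ (W_ip)(w_i)=0 .
\end{equation}

For an integer $l$, let $p_l(t)=\prod_{j=l+1}^{l+a+2}(t-w_j)\in\cP_{a+2}$. By~\eqref{eq:zeros}, the polynomials $W_lp_l,W_{l+1}p_l,\dots,W_{l+a+2}p_l$ are all equal, and they vanish at the $a+2$ distinct roots of $p_l$. They have degree at most $a$, so they are zero. Thus, for each $i$, the map $W_i$ annihilates the $a+3$ polynomials $p_l$ with $i-a-2\le l\le i$.

These polynomials are linearly independent. Indeed, for $l$ in this range, $w_{l+a+3}$ is a root of every $p_{l'}$ with $l<l'\le i$, and it is not a root of $p_l$ because $D\ge a+3$. So they form a basis of $\cP_{a+2}$, and $W_i=0$ for all $i$. Applying $W_i-W_{i-1}$ to the constant polynomial $1$ gives $\phi_i=0$.
\end{proof}

We can now compare $r_a$ with $r_{a-2}$.

\begin{lemma}\label{lem:recursion}
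For $0\le a\le d-3$,
\[
r_a\ge r_{a-2}+(4a+6)\dim Z_a-(2a+5)\,m+(a+1)(a+3)\,n .
\]
\end{lemma}
\begin{proof}
Let $\cT$ be the space of families $\psi=(\psi_{vw})_{(v,w)\in\vec E}$ of polynomials in $\cP_{a+2}$ such that
\begin{enumerate}
\item[(T1)] $\sum_{w\in N(v)}p(w)\psi_{vw}=0$ for every vertex $v$ and every $p\in\cP_a$, and
\item[(T2)] $\psi_{vw}(w)+\psi_{wv}(v)=0$ for every edge $vw$.
\end{enumerate}
All degrees exceed $d\ge a+3$, so Lemma~\ref{lem:local}(a) applies at every vertex. It shows that the families satisfying (T1) form a space of dimension $(a+3)(2m-(a+1)n)$. It also shows that the $2m$ values $\psi_{vw}(w)$ can be prescribed freely in this space, so the $m$ conditions (T2) are independent. Hence
\begin{equation}\label{eq:dimT}
\dim\cT=(2a+5)\,m-(a+1)(a+3)\,n .
\end{equation}

The trace of any $H\in\cF_{a+2,a}$ lies in $\cT$. Indeed, (T1) follows by setting $x=v$ in the flow condition at $v$, and (T2) says that $H_{vw}(v,w)+H_{wv}(w,v)=0$. By Lemma~\ref{lem:division}, the kernel of $\tau$ on $\cF_{a+2,a}$ has dimension at most $\dim\cF_{a,a+2}$. So the codimension $\delta$ of $\tau(\cF_{a+2,a})$ in $\cT$ satisfies
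\begin{equation}\label{eq:delta}
\delta\le\dim\cT-\dim\cF_{a+2,a}+\dim\cF_{a,a+2}.
\end{equation}

We claim that
\begin{equation}\label{eq:kernel}
\dim K_a\le\dim K_{a-2}+\delta .
\end{equation}
To each $F\in K_a$ we associate a linear functional $\Lambda_F$ on $\cT$, given by
\[
\Lambda_F(\psi)=\sum_{v\in V}\Bigl(\sum_{j<i}\phi_j(w_i)\psi_i(w_j)+\frac12\sum_i\phi_i(w_i)\psi_i(w_i)\Bigr).
\]
In the term for $v$, we have written $w_i$ for the head of $e^v_i$, and $\phi_i=(\tau F)_{vw_i}$ and $\psi_i=\psi_{vw_i}$. The map $F\mapsto\Lambda_F$ is linear. We bound its rank and then its kernel.

Let $H\in\cF_{a+2,a}$, and put $T(e,f)=F_f(e)H_e(f)$. For fixed $e$, this is a flow of order $a+2$ times a polynomial in $\cS_{a+2}$. For fixed $f$, it is a flow of order $a$ times a polynomial in $\cS_a$. By Lemma~\ref{lem:flows}(a), we may apply Lemma~\ref{lem:tutte} to $T$. The crossing terms vanish because $F\in K_a$, and the vertex terms add up to $\Lambda_F(\tau H)$. So $\Lambda_F$ vanishes on $\tau(\cF_{a+2,a})$. Consequently, the map $F\mapsto\Lambda_F$ has rank at most $\delta$.

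Suppose now that $\Lambda_F=0$, and fix a vertex $v$. Take any tuple $\psi_1,\dots,\psi_{\deg v}$ that satisfies (T1) at $v$ and has $\psi_i(w_i)=0$ for all $i$. Extending it by zero on all other arcs gives an element of $\cT$, so~\eqref{eq:pair} holds for this tuple. The remaining hypothesis of Lemma~\ref{lem:local}(b) holds because $F\in\cF_{a,a+2}$. Hence $\phi_i=0$ for all $i$. As $v$ was arbitrary, $\tau F=0$.

By Lemma~\ref{lem:division}, we can then write $F_f=Q_fF'_f$ with $F'\in\cF_{a-2,a+4}\subseteq\cF_{a-2,a}$. Since $Q_f(e)\ne0$ for $(e,f)\in\cX$, we have $F'\in K_{a-2}$. The linear map $F\mapsto F'$ is injective, so the kernel of $F\mapsto\Lambda_F$ has dimension at most $\dim K_{a-2}$. This proves~\eqref{eq:kernel}.

Finally, substitute~\eqref{eq:delta} into~\eqref{eq:kernel}, together with
\[
\dim K_a=\dim\cF_{a,a+2}-r_a\qquad\text{and}\qquad\dim K_{a-2}=\dim\cF_{a-2,a}-r_{a-2}.
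\]
The term $\dim\cF_{a,a+2}$ cancels, and we obtain
\[
r_a\ge r_{a-2}+\dim\cF_{a+2,a}-\dim\cF_{a-2,a}-\dim\cT .
\]
The lemma follows from~\eqref{eq:dimF}, \eqref{eq:dimT}, and $s_{a+2}-s_{a-2}=4a+6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
For $a\ge-2$, put $\beta_a=s_a\bigl(m-(a+3)n+s_{a+2}\bigr)$, so that $\beta_{-1}=\beta_{-2}=0$. Let $0\le a\le d-3$. Lemma~\ref{lem:recursion} and Lemma~\ref{lem:flows}(b) give
\begin{align*}
r_a-r_{a-2}&\ge(4a+6)\bigl(m-(a+1)n+s_a\bigr)-(2a+5)m+(a+1)(a+3)n\\
&=(2a+1)\,m-3(a+1)^2\,n+(4a+6)\,s_a .
\end{align*}
The last expression equals $\beta_a-\beta_{a-2}$, because
\[
s_a-s_{a-2}=2a+1,\qquad(a+3)s_a-(a+1)s_{a-2}=3(a+1)^2,\qquad s_{a+2}-s_{a-2}=4a+6 .
\]
Summing over all $a\in\{0,\dots,d-3\}$ with the same parity as $d-3$, we get $r_{d-3}\ge\beta_{d-3}$. By Lemma~\ref{lem:isotropic},
\[
\crn(G)\ge\beta_{d-3}=\binom{d-1}{2}\left(m-dn+\binom{d+1}{2}\right).\qedhere
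\]
\end{proof}

\subsection{Lower bound construction}\label{ssec:lower}

We next show that Theorem~\ref{thm:density} is within $13\%$ of the truth for large $k$. The graphs are those of Pach and T\'oth~\cite{PT}. Their long edges have many more crossings than their short ones, and we gain by spreading the gaps evenly.

\begin{theorem}\label{thm:lower}
Let $c_0=\pi/\sqrt{4\sqrt3-6}>3.26$. For every $\varepsilon>0$ there is a $k_0$ such that, for every $k\ge k_0$ and all sufficiently large $n$, some $k$-gap-planar graph has $n$ vertices and at least $(c_0-\varepsilon)\sqrt k\cdot n$ edges.
\end{theorem}
\begin{proof}
Take a $\lfloor\sqrt n\rfloor\times\lfloor\sqrt n\rfloor$ square of points of $\mathbb Z^2$, and join two points by a segment if their distance is at most $R$. Add isolated vertices to reach $n$ vertices. If $n$ is large in terms of $R$, this graph has $(\frac\pi2R^2-O(R))\,n$ edges. Perturb the points into general position, so slightly that disjoint segments stay disjoint, and let $\Gamma$ be the resulting straight-line drawing. All lengths and vectors below refer to the unperturbed points.

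Fix $\eta>0$ and an integer $q$ with $2/\sqrt q\le\eta$. For $1\le j\le q$, let $A_j$ be the annulus of vectors with length in $\bigl(R\sqrt{(j-1)/q},\,R\sqrt{j/q}\,\bigr]$. Its area is $\pi R^2/q$. An edge has \emph{class $j$} if its vector lies in $A_j$.

Let $e$ be an edge of class $i$ with vector $\mathbf u$, and let $\mathbf v\in A_j\cap\mathbb Z^2$. A segment $[\mathbf p,\mathbf p+\mathbf v]$ meets $e$ only if $\mathbf p$ lies in a closed, possibly degenerate, parallelogram of area $|\det(\mathbf u,\mathbf v)|$ and perimeter at most $4R$. This parallelogram contains at most $|\det(\mathbf u,\mathbf v)|+O(R)$ lattice points. We sum over $\mathbf v$, noting that $\mathbf v$ and $-\mathbf v$ give the same edges and that the mean value of $|\sin|$ is $2/\pi$. The number of edges of class $j$ that cross $e$ is therefore at most
\[
\frac12\int_{A_j}|\det(\mathbf u,\mathbf v)|\,d\mathbf v+O(R^3)\le\frac{\sqrt{ij}}{q^2}R^4+O(R^3).
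\]
If $R$ is large in terms of $\eta$ and $q$, this is at most $\chi_{ij}:=(1+\eta)R^4\sqrt{ij}/q^2$.

Let $E'$ be a set of edges, $m_i$ of them in class $i$. For $h\ge1$, let $L_h=\{i:m_i\ge h\}$, so that $|E'|=\sum_h|L_h|$. Since $\chi_{ij}=\chi_{ji}$, the number of crossings in $\Gamma[E']$ is at most
\[
\frac12\sum_{i,j}\chi_{ij}\min(m_i,m_j)=\sum_{h\ge1}\ \frac12\sum_{i,j\in L_h}\chi_{ij}.
\]
By Theorem~\ref{thm:hall}, the drawing $\Gamma$ is $k$-gap-planar provided that $\frac12\sum_{i,j\in L}\chi_{ij}\le k|L|$ for every nonempty set $L\subseteq\{1,\dots,q\}$.

Write $|L|=(1-\alpha^2)q$ with $0\le\alpha<1$. The average of $\sqrt{i/q}$ over $i\in L$ is largest when $L$ consists of the largest indices. It is thus at most $\mu+1/\sqrt q$, where
\[
\mu=\frac1{1-\alpha^2}\int_{\alpha^2}^1\sqrt t\,dt=\frac23\cdot\frac{1-\alpha^3}{1-\alpha^2}\le1 .
\]
Therefore
\[
\frac1{2|L|}\sum_{i,j\in L}\chi_{ij}\le(1+\eta)R^4\,\frac{1-\alpha^2}{2}\Bigl(\mu+\frac1{\sqrt q}\Bigr)^2\le(1+\eta)R^4\Bigl(\frac29\cdot\frac{(1-\alpha^3)^2}{1-\alpha^2}+\eta\Bigr).
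\]
For $0<\alpha<1$, the derivative of $\frac29(1-\alpha^3)^2/(1-\alpha^2)$ has the sign of $1-2\alpha-2\alpha^2$. So this function is largest at $\alpha=(\sqrt3-1)/2$, where its value is $\kappa=\sqrt3-\frac32$.

Given a large $k$, define $R$ by $k=(1+\eta)(\kappa+\eta)R^4$. Then $\Gamma$ is $k$-gap-planar, and for large $n$ it has
\[
\left(\frac{\pi}{2\sqrt{(1+\eta)(\kappa+\eta)}}-O(k^{-1/4})\right)\sqrt k\cdot n
\]
edges. Since $\pi/(2\sqrt\kappa)=c_0$, it suffices to take $\eta$ small and $k_0$ large.
\end{proof}

\section{Consequences for other families of graphs}\label{sec:other}

A $k$-planar graph satisfies $\crn(G)\le km/2$. The proof of Theorem~\ref{thm:density}, with $k/2$ in place of $k$, gives the following.

\begin{corollary}
A $k$-planar graph with $n$ vertices has at most $\frac34\bigl(3+\sqrt{12k+1}\bigr)\,n$ edges.
\end{corollary}

The coefficient of $\sqrt k\cdot n$ here is $\frac32\sqrt3<2.60$, while the Crossing Lemma of~\cite{BFKP} gives $3.70$. For small $k$, specialized bounds such as those of~\cite{Ack,PRTT,PT} remain better.

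\paragraph{The midrange crossing constant.}
Pach, Spencer, and T\'oth~\cite{PST} proved that the least crossing number of a graph with $n$ vertices and $m$ edges is $(\gamma+o(1))\,m^3/n^2$ for $n\ll m\ll n^2$, where $\gamma$ is a constant. Lepsveridze and Sol\'e-Pi~\cite{LS} recently showed that $\gamma<8/(9\pi^2)<0.0901$. Corollary~\ref{cor:lemma} raises the lower bound on $\gamma$ from about $0.0366$ to
\[
\gamma\ge\tfrac2{27}>0.0740 .
\]

\paragraph{Complete graphs.}
For $K_n$, the bound in Theorem~\ref{thm:cross} equals $\binom{d-1}2\binom{n-d}2$. For $n\ge5$ and $d=\lceil n/2\rceil$, this is the Harary--Hill number
\[
\frac14\Bigl\lfloor\frac n2\Bigr\rfloor\Bigl\lfloor\frac{n-1}2\Bigr\rfloor\Bigl\lfloor\frac{n-2}2\Bigr\rfloor\Bigl\lfloor\frac{n-3}2\Bigr\rfloor ,
\]
which is the crossing number of $K_n$~\cite{OAI}. Thus, for every $d\ge3$, Theorem~\ref{thm:cross} holds with equality for $K_{2d-1}$ and $K_{2d}$.

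\section{Conclusions and open problems}\label{sec:concl}

For large $k$, and $n$ large in terms of $k$, we have placed the density of $k$-gap-planar graphs between $3.26\sqrt k\cdot n$ and $3.68\sqrt k\cdot n$. The following questions remain.

\begin{enumerate}
\item[(i)] What is the correct coefficient? Our upper bound uses gap-planarity only through~\eqref{eq:gap}. By~\cite{PT}, there are graphs with about $\frac{3\pi}{\sqrt8}\sqrt k\cdot n\approx3.33\sqrt k\cdot n$ edges that satisfy~\eqref{eq:gap}, so a smaller coefficient would require a different argument.

\item[(ii)] Bae et al.~\cite{Bae} asked for a tight bound for $2$-gap-planar graphs, and we have not answered this. Theorem~\ref{thm:cross} with $d=6$ gives $7.5n-26.25$ for $n\ge6$, which for large $n$ is weaker than the bound $7.39n$ that follows from~\cite{BFKP}. Can the algebraic method be combined with discharging?

\item[(iii)] Theorem~\ref{thm:cross} is tight for complete graphs. Can the coefficient of $n$ be lowered when $n$ is much larger than $d$, so as to give $\gamma>2/27$?

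\item[(iv)] The bound $5n-10$ of~\cite{Bae} also covers multigraphs drawn without homotopic parallel edges. Lemma~\ref{lem:local} needs the neighbors of a vertex to be distinct. Does Theorem~\ref{thm:density} extend to multigraphs with simple drawings of this kind?
\end{enumerate}

\end{document}
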